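# A general endomorphism of projective space has no special subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gauthier and Taflin proved that the endomorphisms of $\mathbb P^2$ having a special curve of bounded degree are not Zariski dense. We give a short algebraic proof, in which the exceptional set does not depend on the degree of the curve. The same method proves the DeMarco–Mavraki sparsity conjecture in every dimension.

## 1. Introduction

We work over $\mathbb C$ and fix $k,d\ge2$. Let $\mathrm{End}_d^k$ be the irreducible affine variety of endomorphisms of $\mathbb P^k$ of degree $d$. Let $\mathrm{Poly}_d^k$ be the space of polynomial maps of $\mathbb A^k=\mathbb P^k\setminus H_\infty$ that extend to such endomorphisms.

Subvarieties and curves are irreducible, genus means geometric genus, and the topology is the Zariski topology. *General* means outside a proper closed subset, and *very general* means outside a countable union of them.

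A proper subvariety $Y\subset\mathbb P^k$ is *$f$-special* if there are a closed set $Z\supset Y$, an integer $a\ge1$ and a polarized endomorphism $\psi$ of $Z$ such that $f^a(Z)=Z$, $\psi$ commutes with $f^a|_Z$, and $Y$ is $\psi$-preperiodic. Here *polarized* means that $\psi^*A\simeq A^{\otimes\ell}$ for some ample $A$ and some $\ell\ge2$. The components of a reducible special set are special, so irreducibility costs nothing.

### Previous results

DeMarco and Mavraki [DM, Conjecture 4.1] conjectured that, for each $D$, a general $f\in\mathrm{End}_d^k$ has no special subvariety of positive dimension and degree at most $D$. Fakhruddin [Fa] had excluded preperiodic subvarieties for very general $f$. Gauthier, Taflin and Vigny [GTV] proved that the critical hypersurface of a general $f$ is not preperiodic.

Gauthier and Taflin [GT] proved the conjecture for $k=2$. For all $k$, and for both $\mathrm{End}_d^k$ and $\mathrm{Poly}_d^k$, they also proved two weaker statements: special pairs $(Y,f)$ with $\deg Y=D$ are not dense, and for general $f$ these $Y$ lie in a hypersurface of bounded degree. Their proof for $k=2$, the only one I know of, uses arithmetic equidistribution, bifurcation currents, blenders, degenerations, and Y. Zhang's theorem on centralizers [Zh].

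### What is new

**Theorem 1.** *A general $f\in\mathrm{End}_d^k$ has no special curve.*

For $k=2$ this is the theorem of Gauthier and Taflin, with one exceptional set for all $D$. Its complete proof occupies §§2–5 and uses none of the tools just listed. Sections 6 and 7 extend the method.

**Theorem 2.**

(i) *A general $f\in\mathrm{End}_d^k$ has no special subvariety of positive dimension.*

(ii) *For a general $f\in\mathrm{Poly}_d^k$, the only special subvariety of positive dimension is $H_\infty$.*

This proves the conjecture in all dimensions and contains the two weaker statements above. The paper [GT] also proves a uniform bound for preperiodic *points* of polynomial maps. That result is not addressed here.

Beyond textbook material, the proof of Theorem 1 uses two results.

**(F)** [Fa, Theorem 1.2] *For very general $f\in\mathrm{End}_d^k$, every periodic subvariety is a point or $\mathbb P^k$.*

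**(S)** (Siu; see [La, Theorem 2.2.15]) *If $A,B$ are nef divisors on a projective variety of dimension $n$ and $A^n>nA^{n-1}B$, then $A-B$ is big.*

Result (F) is also an input of [GT]. The difficulty in both proofs is the passage from very general to general maps.

### Outline and sources

A special curve gives an infinite backward orbit of curves of genus at most one, and $f$ fails to be birational on a positive proportion of them (§2). This produces curves on the double point variety of a fixed iterate of $f$. That variety carries symmetric differentials, so each of these curves has bounded degree or satisfies a fixed differential equation (§3). If this happened for a dense set of maps, Noetherian induction would produce a differential equation preserved by a general map (§5). We show in §4 that this is impossible.

Controlling curves of low genus by symmetric differentials is Bogomolov's idea [Bo]. Our use of (S) resembles its use in [Ha] and [Br]. The density argument is modelled on [BGT]. Invariant webs on surfaces are studied in [FP].

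Until §7 we write $M=\mathrm{End}_d^k$. For $E\subset M\times X$, we write $E_f\subset X$ for the fibre over $f$.

## 2. Chains

A *chain* for $f$ is a sequence $Y_0,Y_1,\dots$ of subvarieties of dimension $u$, where $1\le u<k$, such that $f(Y_j)=Y_{j-1}$. An index $j$ is a *collapse* if $f:Y_j\to Y_{j-1}$ is not birational.

**Lemma 3.**

(i) *If $f$ has a special curve, it has a chain of curves of genus at most $1$.*

(ii) *In any chain, the collapses have lower density at least $1/k$.*

*Proof.* (i) Take $Z,a,\psi$ as in the definition. Then $Z$ contains a $\psi$-periodic curve. Every such curve has a self-map of degree at least $2$, so has genus at most $1$.

Suppose $\psi^b(C)=C$. The curves $C'\subset Z$ with $f^a(C')=C$ form a finite nonempty set, which $\psi^b$ maps into itself. Hence one of them is $\psi$-periodic. Repeat this step and insert the intermediate images under $f$. These also have genus at most $1$.

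(ii) Let $e_j\le d^k$ be the degree of $Y_j\to Y_{j-1}$. Then $e_j\deg Y_{j-1}=d^u\deg Y_j$, so $e_1\cdots e_n\ge d^n/\deg Y_0$. Thus at least $n/k-O(1)$ of $e_1,\dots,e_n$ exceed $1$. ∎

## 3. The main inequality

**Proposition 4.** *There are an integer $m\ge1$ and a proper closed subset $E\subset M\times T\mathbb P^k$ with the following property. Let $f\in M$, let $\Gamma$ be a smooth projective curve, and let $x,y:\Gamma\to\mathbb P^k$ be nonconstant maps with*
$$f^m\circ x\ne f^m\circ y,\qquad f^{m+1}\circ x=f^{m+1}\circ y .$$
*If $dx(T\Gamma)\not\subset E_f$, then*
$$2g(\Gamma)-2\ \ge\ (k-1)\deg x^*\mathcal O(1).$$

*Proof.* Put $q=d^m$; we choose $m$ in Step 3. For $n\ge0$ let
$$W_n=\{(f,x,y)\in M\times\mathbb P^k\times\mathbb P^k:\ f^n(x)\ne f^n(y),\ f^{n+1}(x)=f^{n+1}(y)\}.$$
For $x\neq y$ and any $z$, the conditions $f(x)=f(y)=z$ are $2k$ independent linear conditions on the coefficients of $f$. So $W_0$ is irreducible. The map $W_m\to W_0$ given by $(f,x,y)\mapsto(f,f^mx,f^my)$ is a base change of a finite flat map. Hence *every irreducible component of $W_m$ maps onto $W_0$.*

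Let $W\subset W_m$ be the open set where $f^{m+1}(x)$ lies outside
$$A_f=H_\infty\cup f^{m+1}\big(H_\infty\cup\mathrm{Crit}\,f^{m+1}\big).$$
The map $(f,x,y)\mapsto(f,x)$ is étale on $W$. So $W$ is smooth, and each $W_f\subset\mathbb A^{2k}$ is smooth of dimension $k$.

Fix a component $W'$ of $W$ and put
$$V^\circ=\{(f,(x,y),[\xi:\eta]):\ (f,x,y)\in W',\ (\xi,\eta)\text{ is tangent to }W_f\text{ at }(x,y)\}.$$
Let $V$ be its closure in $M\times\mathbb P^{2k}\times\mathbb P^{2k-1}$. Let $H$ and $L$ be the hyperplane classes of $\mathbb P^{2k}$ and $\mathbb P^{2k-1}$. We estimate intersection numbers on the generic fibre of $V\to M$, which has dimension $2k-1$.

**Step 1: $L^{2k-2}H\le k(2dq)^{2k-1}$.**

Write $f^{m+1}=[F_0:\dots:F_k]$ and $N=2dq$. For $1\le i\le k$ put $G_i=F_i(x)F_0(y)-F_i(y)F_0(x)$. Near each of its points, $V^\circ_f$ is cut out by the equations $G_i=0$ and $dG_i(\xi,\eta)=0$. These homogenize to bidegrees $(N,0)$ and $(N,1)$.

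Adding $2k-2$ general hyperplanes of class $L$ and one of class $H$ gives a square system with at least $L^{2k-2}H$ isolated solutions. By Bézout's theorem on $\mathbb P^{2k}\times\mathbb P^{2k-1}$, the number of isolated solutions is at most
$$(NH)^k(NH+L)^kL^{2k-2}H=kN^{2k-1}.$$

**Step 2: $L^{2k-1}\ge (q(q-1))^k$.**

The number $L^{2k-1}$ is the degree of $V\to M\times\mathbb P^{2k-1}$. The target is smooth, so this degree is at least the number of isolated points in any one fibre.

Let $P(s)=s^d+1$ and $f_0(z)=(P(z_1),\dots,P(z_k))$. Let $\zeta\ne1$ be a $d$-th root of unity, and consider the plane curve
$$\Delta=\{(s,t):P^m(s)=\zeta P^m(t)\}.$$
The finite critical values of $P^m$ are positive integers, so none is $\zeta$ times another. Hence $\Delta$ is smooth. It also has $q$ distinct points at infinity. Its closure is therefore a smooth irreducible curve of degree $q$, transverse to the line at infinity. Its tangent direction is given by two partial derivatives of degree $q-1$ with no common zero on it. So a general direction is tangent to $\Delta$ at exactly $q(q-1)$ points.

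Take a general $z\in\mathbb A^k$, so that $(f_0,\zeta z,z)\in W_0$. The closure of $W'$ in $W_m$ has a point above it. Since $z$ is general, this point lies in $W$, hence in $W'$. It also lies on $\{f_0\}\times\Delta^k$, where
$$\Delta^k=\{(x,y):(x_i,y_i)\in\Delta\text{ for all }i\}.$$
As $\Delta^k$ is irreducible of dimension $k$, the set $W_{f_0}\cap\Delta^k$ is a connected component of $W'_{f_0}$.

A vector $(\xi,\eta)$ is tangent to $\Delta^k$ exactly when each $(\xi_i,\eta_i)$ is tangent to $\Delta$. For general $[\xi:\eta]$, this gives $(q(q-1))^k$ isolated points in the fibre of $V$ over $(f_0,[\xi:\eta])$.

**Step 3: the set $E$.**

The lower bound grows like $q^{2k}$ and the upper bound like $q^{2k-1}$. So we can fix $m$ such that, for every component $W'$,
$$L^{2k-1}>(2k-1)(k+1)\,L^{2k-2}H .$$
The geometric components of the generic fibre are conjugate, so the inequality holds on each of them. By (S), $L-(k+1)H$ is big on the generic fibre. As $M$ is affine, a positive multiple of $L-(k+1)H$ has a nonzero section $\sigma$ on $V$.

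Let $E$ be the closure of the set of $(f,x,\xi)\in M\times T\mathbb P^k$ such that either

- $f^{m+1}(x)\in A_f$, or
- for some component $W'$, the section $\sigma$ vanishes at a point $(f,(x,y),[\xi:\eta])$ of $V^\circ$.

Both loci have dimension less than $\dim M+2k$, so $E$ is proper.

**Step 4: the estimate.**

Suppose $dx(T\Gamma)\not\subset E_f$. Then $(f,(x,y),[dx:dy])$ defines a morphism from $\Gamma$ to one of the varieties $V$, and $\sigma$ does not vanish identically on its image. Hence
$$\deg_\Gamma L\ge(k+1)\deg_\Gamma H.$$
Let $\Pi$ be the pullback to $\Gamma$ of the hyperplane at infinity of $\mathbb P^{2k}$. The forms $dx_i$ and $dy_i$ are sections of $K_\Gamma(2\Pi)$, so
$$\deg_\Gamma L\le 2g(\Gamma)-2+2\deg_\Gamma H.$$
Since $\deg_\Gamma H\ge\deg x^*\mathcal O(1)$, the proposition follows. ∎

Fix $m$ and $E$ from now on, and put $\delta=2d^{k(m+1)}$. For a subvariety $Y$, let $TY\subset T\mathbb P^k$ be the closure of the tangent bundle of its smooth locus.

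**Corollary 5.** *Let $C$ be a curve of genus at most $1$ such that $f$ is not birational on $f^m(C)$. Then $TC\subset E_f$ or $\deg C\le\delta$.*

*Proof.* Let $\phi:\tilde C\to\tilde C'$ be the map of normalizations induced by $f^{m+1}$. It has degree $e\le d^{k(m+1)}$. By Riemann–Hurwitz, its ramification divisor $R_\phi$ has degree at most $2e$.

By hypothesis, $\tilde C\times_{\tilde C'}\tilde C$ has a component on which the two projections $x,y$ satisfy $f^m\circ x\ne f^m\circ y$. Let $\Gamma$ be its normalization. Both projections $\Gamma\to\tilde C$ have the same degree $b$.

If $\phi$ has ramification indices $e_1,e_2$ at $x(\tau),y(\tau)$, then $x$ has index $e_2/\gcd(e_1,e_2)$ at $\tau$. Therefore
$$R_x\le y^*R_\phi. \tag{1}$$
It follows that $2g(\Gamma)-2\le\deg R_x\le2be$. If $TC\not\subset E_f$, Proposition 4 gives $b\deg C\le2be$. ∎

## 4. Good maps

Call $f\in M$ *good* if it has the following properties.

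- **(G1)** If $Y\subset\mathbb P^k$ is closed and infinite, and $f^a(Y)\subset Y$ for some $a\ge1$, then $Y=\mathbb P^k$.
- **(G2)** The critical divisor $R$ of $f$ is reduced and irreducible.
- **(G3)** There are fixed points $p,p'$ whose backward orbits avoid $R$ and whose $2k$ multipliers are multiplicatively independent.

The backward orbits of $p$ and $p'$ are then infinite and forward invariant, so they are dense by (G1).

**Lemma 6.** *No countable union of proper closed subsets of $M$ contains all good maps.*

*Proof.* By (F), property (G1) holds for very general $f$.

The map sending $(f,x)$ to the $1$-jet of $f$ at $x$ is a submersion, and matrices of corank at least $2$ have codimension $4$. By generic smoothness, for general $f$ the scheme $R$ is smooth outside a set of codimension at least $4$ in $\mathbb P^k$. A reducible or nonreduced hypersurface is singular along a set of codimension at most $2$ in $\mathbb P^k$. So (G2) holds for general $f$.

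For (G3), consider $f_1(z)=(z_i^d+\lambda_iz_i)_{1\le i\le k}$, with $\lambda_1,\dots,\lambda_k$ large and algebraically independent over $\mathbb Q$. The critical points of each factor escape to infinity. The origin is fixed with multipliers $\lambda_i$, and a point with $z_i^{d-1}=1-\lambda_i$ for all $i$ is fixed with multipliers $d-(d-1)\lambda_i$. So $f_1$ satisfies (G3).

On a small Euclidean ball around $f_1$, these fixed points and multipliers vary holomorphically. There (G3) fails only on a countable union of proper analytic subsets. Baire's theorem concludes the proof. ∎

Let $\rho$ be a rational representation of $\mathrm{GL}_k$ in which a scalar $t$ acts as $t^w$. Let $T^\rho$ be the vector bundle associated with $T=T\mathbb P^k$ and $\rho$.

**Lemma 7.** *Let $f$ be good, and let $\mathcal S$ be a subbundle of $T^\rho$ over a dense open set. Suppose that $df_x$ maps $\mathcal S_x$ onto $\mathcal S_{f(x)}$ for general $x$. Then $\mathcal S_x$ is stable under $\mathrm{GL}(T_x)$ for general $x$.*

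*Proof.* Taking an exterior power, we may assume that $\mathcal S$ has rank one. It is then spanned by a section $G$ of some twist $T^\rho(b)$ with no zeros in codimension one. By invariance,
$$\rho(df)^{-1}(G\circ f)=hG,$$
where $h$ is a rational section of $\mathcal O((d-1)b)$ with no zeros or poles outside $R$. By (G2), $h=c(\det df)^n$ with $c\in\mathbb C^*$ and $n\in\mathbb Z$. Comparing degrees gives $b=n(k+1)$, that is, $\mathcal O(b)=(\det T)^n$. After replacing $\rho$ by $\rho\otimes\det^n$, we have $G\in H^0(T^\rho)$ and
$$G(f(x))=c\,\rho(df_x)\,G(x)\qquad(x\notin R).\tag{2}$$

If $G(p)=0$, then $G$ vanishes on the dense backward orbit of $p$, which is absurd. The same holds for $p'$. So $c^{-1}$ is an eigenvalue of both $\rho(df_p)$ and $\rho(df_{p'})$. Hence $c^{-1}=\lambda^\alpha=\lambda'^{\beta}$, where $\lambda,\lambda'$ are the tuples of multipliers and $\alpha,\beta\in\mathbb Z^k$ are weights of $\rho$. By (G3), $\alpha=0$. Therefore $w=0$: the entries of every weight of $\rho$ sum to zero.

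Let $v_1,\dots,v_k$ be any basis of $T_x$, and let $\ell$ be the line through $x$ tangent to $v_1$. There is a splitting $T|_\ell=\mathcal O(2)\oplus\mathcal O(1)^{k-1}$ whose summands are spanned at $x$ by $v_1,\dots,v_k$. The part of $T^\rho|_\ell$ of weight $\alpha$ is then a sum of copies of $\mathcal O(\alpha_1)$. So $G(x)$ has no component of weight $\alpha$ with $\alpha_1<0$.

The same argument applies to $\alpha_2,\dots,\alpha_k$. Since $\sum\alpha_i=0$, the vector $G(x)$ has weight zero. It is thus fixed by every maximal torus, hence by $\mathrm{GL}(T_x)$. ∎

For $1\le v<k$ and $r\ge1$, let $J=J_{v,r}\to\mathbb P^k$ be the bundle of $r$-jets of maps $(\mathbb C^v,0)\to\mathbb P^k$. Thus $J_{1,1}=T\mathbb P^k$. Composition with $f$ is a dominant morphism $f_*:J\to J$.

Call a closed set $\Sigma\subset J$ an *$f$-structure* if $f_*^a(\Sigma)\subset\Sigma$ for some $a\ge1$, and the fibre $\Sigma_x$ over a general point $x$ contains an immersive jet. If $\Sigma\ne J$ is an $f$-structure, then $\bigcup_{0\le i<a}f_*^{-i}(\Sigma)$ is an $f$-structure different from $J$ for which $a=1$.

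Let $B_r\subset J_{1,r}$ be the set of jets $\gamma(t)$ on which some nonzero form of degree $\delta$ vanishes modulo $t^{r+1}$. It is closed. It contains all jets of maps into curves of degree at most $\delta$, because such a curve lies on a hypersurface of degree $\delta$.

**Lemma 8.** *Let $f$ be good.*

(i) *If an $f$-structure $\Sigma\subset T\mathbb P^k$ is stable under scaling, then $\Sigma=T\mathbb P^k$.*

(ii) *For large $r$, the set $B_r$ contains no $f$-structure.*

*Proof.* (i) Suppose $\Sigma\ne T\mathbb P^k$. We may assume $a=1$. Let $I_x\subset S^nT_x^*$ be the space of forms of degree $n$ vanishing on $\Sigma_x$. For large $n$, these spaces form a nonzero proper subbundle over a dense open set. We have $df_x^*(I_{f(x)})\subset I_x$, with equality for general $x$ by dimension. By Lemma 7, $I_x$ is stable under $\mathrm{GL}(T_x)$. This contradicts the irreducibility of $S^nT_x^*$.

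(ii) By (G3), there are no resonances at $p$. So in suitable formal coordinates at $p$, the map $f$ is a diagonal matrix $\Lambda$. The Zariski closure of a coordinate axis is infinite and invariant. By (G1), no nonzero form vanishes on an axis. The forms of degree $\delta$ form a finite-dimensional space. Hence, for large $r$, the set $B_r$ contains no immersive jet at $p$ that lies in an axis.

Suppose $\Sigma\subset B_r$ is an $f$-structure. The backward orbit of $p$ is dense and avoids $R$, so $\Sigma_p$ contains an immersive jet $\gamma$. It then contains $\Lambda^{an}\gamma$ for all $n\ge0$. By (G3), the matrices $\Lambda^{an}$ are dense in the space of all diagonal matrices. So $\Sigma_p$ contains the projection of $\gamma$ to each axis. One of these projections is immersive, a contradiction. ∎

## 5. Proof of Theorem 1

Let $S\subset M$ be dense, and suppose that each $f\in S$ has a chosen chain $(Y^f_j)$ of dimension $u$. Let $J=J_{v,r}$ with $v\le u$. For a subvariety $Y$, let $JY\subset J$ be the closure of the set of jets of maps into the smooth locus of $Y$. Then $f_*(JY)\subset J(f(Y))$.

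Call a closed set $F\subset M\times J$ *frequent* if there is $\varepsilon>0$ such that, for a dense set of $f\in S$, the set
$$\{j:\ JY^f_j\subset F_f\}$$
has upper density at least $\varepsilon$.

**Lemma 9.** *If $F$ is frequent, then for general $f\in M$ the fibre $F_f$ contains an $f$-structure. When $J=T\mathbb P^k$, this structure can be taken stable under scaling.*

*Proof.* By Noetherianity we may assume that $F$ is a minimal frequent set. Then $F$ is the closure of the union of the sets $\{f\}\times JY_j^f$ that it contains. In particular, immersive jets are dense in $F$, and $F$ is stable under scaling when $J=T\mathbb P^k$.

Let $N=\lceil2/\varepsilon\rceil$. In a set of positive integers of upper density at least $\varepsilon$, the elements at distance more than $N$ from their predecessor have upper density at most $\varepsilon/2$. So for some $1\le a\le N$, the $j$ such that both $j$ and $j-a$ lie in the set have upper density at least $\varepsilon/(2N)$. As $M$ is irreducible, one value of $a$ works for a dense set of $f$.

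Put $\Phi(f,\gamma)=(f,f_*\gamma)$. We have shown that $F\cap\Phi^{-a}(F)$ is frequent. By minimality, $\Phi^a(F)\subset F$.

Let $\mathcal Y$ be the closure of the image of $F$ in $M\times\mathbb P^k$. Then $f^a(\mathcal Y_f)\subset\mathcal Y_f$ for all $f$. The fibre $\mathcal Y_f$ is infinite for a dense set of $f$, hence for general $f$ by constructibility. By (G1) and Lemma 6, $\mathcal Y_f=\mathbb P^k$ for a dense set of $f$. So $\mathcal Y=M\times\mathbb P^k$.

The image of the set of immersive jets in $F$ is therefore dense and constructible, so it contains a dense open subset of $M\times\mathbb P^k$. Thus $F_f$ is an $f$-structure for general $f$. ∎

**Proof of Theorem 1.** Suppose that the set $S$ of maps having a special curve is dense. By Lemma 3(i), each $f\in S$ has a chain $(C_j^f)$ of curves of genus at most $1$. If $j$ is a collapse, Corollary 5 gives
$$TC^f_{j+m}\subset E_f\qquad\text{or}\qquad\deg C^f_{j+m}\le\delta .$$
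By Lemma 3(ii), one of these alternatives holds on a set of $j$ of upper density at least $1/(2k)$. It is the same alternative for a dense set of $f$.

In the first case, $E$ is frequent. Since $E_f\neq T\mathbb P^k$ for general $f$, Lemma 9 contradicts Lemmas 6 and 8(i).

In the second case, $M\times B_r$ is frequent for every $r$. By Lemma 9, for very general $f$ every $B_r$ contains an $f$-structure. This contradicts Lemmas 6 and 8(ii). ∎

## 6. Subvarieties of higher dimension

We now prove Theorem 2(i). We need one more classical result.

**(MM)** (Miyaoka–Mori [MM]; see [Ko, Theorem II.5.8]) *Let $X$ be a projective variety, $H$ an ample divisor, and $C$ a complete curve in the smooth locus of $X$ with $K_X\cdot C<0$. Through each point of $C$ passes a rational curve of $H$-degree at most $2\dim X\,(H\cdot C)/(-K_X\cdot C)$.*

For a subvariety $Y$ of dimension $u$, with normalization $\tilde Y$ and hyperplane class $H$, put
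$$\kappa(Y)=K_{\tilde Y}\cdot H^{u-1}/H^u .$$
Let $\psi$ be an endomorphism of $\mathbb P^k$ of degree $\ell$, and let $R_\psi$ be the ramification divisor of the induced map of normalizations. Then
$$\kappa(Y)=\ell\,\kappa(\psi(Y))+R_\psi\cdot H^{u-1}/H^u\ \ge\ \ell\,\kappa(\psi(Y)).\tag{3}$$
So if $\ell\ge2$, then $\psi$-periodic subvarieties have $\kappa\le0$. So do their images under any endomorphism.

The next lemma replaces Corollary 5. Put $Q=d^{m+1}$.

**Lemma 10.** *Let $1\le u<k$. There are $r\ge1$ and a proper closed set $B\subset J_{u,r}$ with the following property. If $\dim Y=u$, $\kappa(Y)\le0$, and $f$ is not birational on $f^m(Y)$, then*
$$TY\subset E_f\qquad\text{or}\qquad J_{u,r}\big(f^{m+1}(Y)\big)\subset B.$$

*Proof.* Let $B$ be the closure of the set of immersive jets whose image contains, to order $r$, a curve of degree at most $2uQ$ that is smooth at the base point.

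Through a given point, $r$-jets of unparametrized smooth curves form a homogeneous space of dimension $r(k-1)$. Those inside a given smooth $u$-fold form a subvariety of dimension $r(u-1)$. So containing a given curve imposes $r(k-u)$ conditions on an immersive jet at that point. Pointed curves of degree at most $2uQ$ form a family whose dimension does not depend on $r$. Hence $B\ne J_{u,r}$ for large $r$.

Suppose $TY\not\subset E_f$, and put $Y'=f^{m+1}(Y)$. Let $X$ be the normalization of a component of $\tilde Y\times_{\tilde Y'}\tilde Y$ that dominates $\tilde Y'$ and on which $f^m\circ x\ne f^m\circ y$. The classes $x^*H$ and $y^*H$ are numerically equal, since their $Q$-th multiples agree; we denote them by $H$.

Inequality (1) holds along every prime divisor of $X$, by the same local computation. With (3), it gives
$$K_X\cdot H^{u-1}/H^u\ \le\ 2\kappa(Y)-Q\kappa(Y')\ \le\ -Q\kappa(Y').$$
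Let $\Gamma\subset X$ be the pullback under $x$ of a general linear space of codimension $u-1$. By Bertini's theorems it is a smooth irreducible curve in the smooth locus of $X$. Tangent vectors to general linear sections are dense in $TY$, so Proposition 4 applies to $\Gamma$. By adjunction,
$$k-1\ \le\ (2g(\Gamma)-2)/H^u\ \le\ u-1-Q\kappa(Y').$$
Thus $\kappa(Y')\le-1/Q$.

Apply (MM) to general linear curve sections of $\tilde Y'$. The curves of degree at most $2uQ$ in $Y'$ have dense union, so their smooth points are dense in $Y'$. Hence $J_{u,r}Y'\subset B$. ∎

The next lemma replaces Lemma 8(ii). Its proof follows the pattern of Cartan's classification of primitive pseudogroups.

**Lemma 11.** *If $f$ is good and $u<k$, the only $f$-structure in $J=J_{u,r}$ is $J$.*

*Proof.* Suppose $\Sigma\ne J$ is an $f$-structure. We may assume $a=1$. Among the components of $\Sigma$ that dominate $\mathbb P^k$ and contain an immersive jet, keep only those of maximal dimension. Their union is still forward invariant, because $f_*$ is étale over $\mathbb P^k\setminus R$.

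For general $x$, the sets $f_*\Sigma_x\subset\Sigma_{f(x)}$ have the same pure dimension and the same number of components, so they are equal. By étaleness, every component of $f_*^{-1}(\Sigma)$ over $\mathbb P^k\setminus R$ dominates $\mathbb P^k$. Hence
$$f_*\Sigma_x=\Sigma_{f(x)}\qquad\text{for all }x\notin R.\tag{4}$$

Let $\mathfrak g_x$ be the Lie algebra of the stabilizer of $\Sigma_x$ in the group of $r$-jets of biholomorphisms fixing $x$. Its elements are $r$-jets of vector fields vanishing at $x$. For $1\le j\le r$, let $\mathfrak g^j_x\subset S^jT_x^*\otimes T_x$ be the space of leading terms of degree $j$. Over a dense open set, these spaces form subbundles. By (4) and Lemma 7, they are stable under $\mathrm{GL}(T_x)$.

Let $\mathcal E=\sum z_i\partial_i$ be the Euler field, and let $\mathfrak d_j$ be the space of divergence-free homogeneous fields of degree $j$. Recall that
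$$S^jT_x^*\otimes T_x=\mathfrak d_j\oplus S^{j-1}T_x^*\cdot\mathcal E$$
is a sum of two irreducible representations of different dimensions. We show that $\mathfrak g_x^j\supset\mathfrak d_j$ for general $x$ and all $j\le r$.

*Degree $1$.* The stabilizer of $\Sigma_p$ contains the jet of $f$. By (G3), its image in $\mathrm{GL}(T_p)$ contains a maximal torus. By (4), the same holds on the dense backward orbit of $p$. So $\mathfrak g^1_x=\mathfrak{gl}(T_x)$ for general $x$.

*Degree $2$.* Suppose $r\ge2$ and $\mathfrak g_x^2\not\supset\mathfrak d_2$. Then $\mathfrak g^2_x\subset T_x^*\cdot\mathcal E$. In affine coordinates centred at a general $x$, choose an element $\mathcal E+\theta_x+\cdots$ of $\mathfrak g_x$ with $\theta_x$ quadratic. The term $\theta_x$ is well defined modulo $T_x^*\cdot\mathcal E$.

A coordinate change $z\mapsto z+\beta(z)+\cdots$ with $\beta$ quadratic replaces $\theta_x$ by $\theta_x+\beta$. For projective changes, $\beta\in T_x^*\cdot\mathcal E$. So $\theta$ is a rational section of $(S^2T^*\otimes T)/T^*$. By (4),
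$$\theta_{f(x)}=df_x\cdot(\theta_x+\beta_x),\qquad\beta_x=\tfrac12\,df_x^{-1}\,d^2f_x.\tag{5}$$

By (5), a prime divisor $D\ne R$ is a pole of $\theta$ if and only if $f(D)$ is. There are finitely many poles, and no divisor is preperiodic by (G1). So if there is a pole, its forward orbit reaches $R$, and $R$ is a pole. But then any backward orbit of $R$ consists of infinitely many distinct poles. Hence $\theta$ has no poles and is regular.

On a line $\ell$, the map $v\mapsto\theta(v)\bmod v$ is a morphism from $(T\ell)^{\otimes2}=\mathcal O(4)$ to the normal bundle $\mathcal O(1)^{k-1}$. It must vanish. By (5), $\beta_x(v)$ is then always proportional to $v$, so $f$ maps lines to lines. The line through $p$ and $p'$ is therefore invariant, contradicting (G1).

*Higher degrees.* We have $[\mathfrak g^2_x,\mathfrak g^j_x]\subset\mathfrak g_x^{j+1}$ for $j<r$, and
$$[z_1^2\partial_1-2z_1z_2\partial_2,\ z_1^j\partial_2]=(j+2)\,z_1^{j+1}\partial_2 .$$
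By induction and irreducibility, $\mathfrak g^j_x\supset\mathfrak d_j$ for all $j\le r$.

Now take an immersive $\gamma\in\Sigma_x$. Choose linear coordinates so that the image $U$ of $d\gamma_0$ lies in $\{z_k=0\}$. Every homogeneous polynomial map $U\to T_x$ of degree $j$ is the restriction of an element of $\mathfrak d_j$. Indeed, extend it to a field $\xi$ independent of $z_k$, and subtract $z_k(\operatorname{div}\xi)\,\partial_k$.

So the map $\mathfrak g_x\to T_\gamma J_x$, $\xi\mapsto\xi\circ\gamma$, is onto in each degree of the filtration by order. The orbit of $\gamma$ is therefore open in $J_x$. Hence $\Sigma_x=J_x$ for general $x$, a contradiction. ∎

**Proof of Theorem 2(i).** Let $Y$ be $f$-special of positive dimension, with data $Z,a,\psi$. If $Z\ne\mathbb P^k$, a component of $Z$ containing $Y$ is $f$-periodic. We then replace $Y$ by this component and $(Z,\psi)$ by $(\mathbb P^k,f)$. So we may assume $Z=\mathbb P^k$. The construction in Lemma 3(i), together with (3), gives a chain all of whose members have $\kappa\le0$.

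Suppose such chains exist for a dense set of $f$. We may assume they all have the same dimension $u$. By Lemmas 3(ii) and 10, either $E$ or $M\times B$ is frequent. Lemma 9 then contradicts Lemmas 6 and 11. ∎

## 7. Polynomial maps

Let $M=\mathrm{Poly}_d^k$. Write $f=f_d+f_{d-1}+\cdots$ in homogeneous parts, and put $f_\infty=f|_{H_\infty}$. The map $f\mapsto f_\infty$ is onto $\mathrm{End}_d^{k-1}$. We first need an analogue of (F). The analysis at infinity is close to that in [Xi].

**Lemma 12.** *A very general $f\in M$ has no proper periodic subvariety $Y\not\subset H_\infty$ of positive dimension.*

*Proof.* If $\dim Y\ge2$, the components of $Y\cap H_\infty$ contradict (F) for $f_\infty$. So let $Y$ be a curve. For very general $f$, no periodic point of $f_\infty$ is critical [Fa, Corollary 3.5].

The places of $Y$ at infinity form a finite totally invariant set for a self-map of $\tilde Y$ of degree at least $2$. So $\tilde Y=\mathbb P^1$ and there are at most two such places. Let $F=f^n$ fix $Y$ and each place, and put $N=d^n$. In a Böttcher coordinate at a place, $Y$ has a parametrization $\gamma\in\mathbb C((1/t))^k$ with a pole, satisfying
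$$F(\gamma(t))=\gamma(t^N).$$

Any such solution has the form $vt^\mu+z+O(1/t)$, with $[v]$ periodic for $f_\infty$. Indeed, suppose the second term is $v_1t^\nu$ with $0<\nu<\mu$. The differential of the top-degree part of $F$ is invertible at $v$. So the left side has a nonzero term of degree $(N-1)\mu+\nu$, and the right side has none.

The series $f\circ\gamma$ satisfies the same equation, so it has no term of degree $(d-1)\mu$. This gives
$$z=z(v):=-\big(d(f_d)_v\big)^{-1}f_{d-1}(v).$$

If there is one place, then $Y$ is bounded modulo $v$, so $Y$ is the line $z(v)+\mathbb Cv$. The same applies to $f(Y)$. Hence
$$f(z(v))\in z(f_d(v))+\mathbb Cf_d(v).$$
If there are two places, then $t$ is a global coordinate and $\gamma=vt^\mu+z+v't^{-\mu'}$ with $[v]\ne[v']$. Hence $z(v)=z(v')$.

For fixed $f_d$ there are countably many periodic points $[v],[v']$. The first relation is destroyed by varying the constant term of $f$, and the second by varying $f_{d-1}$. For each period the relations are constructible conditions on $f$. So neither holds for very general $f$. ∎

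**Proof of Theorem 2(ii).** We claim that a general $f\in M$ has no chain of curves of genus at most $1$ that meet $\mathbb A^k$. The proof is that of §§3–5, whose two explicit maps are polynomial. Only the following changes are needed.

1. In Proposition 4, take $W_n\subset M\times\mathbb A^k\times\mathbb A^k$.

2. In (G1) and in the proof of Lemma 9, read "infinite" as "having infinite intersection with $\mathbb A^k$". Use Lemma 12 in place of (F). The fixed points in (G3) are affine.

3. In (G2), let $R$ be the closure of the affine critical divisor. As before, for general $f$ its affine singular locus has codimension at least $4$. Two components would thus meet along a divisor of $H_\infty$. This is impossible, because $R\cap H_\infty$ is the critical divisor of $f_\infty$, which is reduced.

4. Lemma 8(i) is proved as follows. Over $\mathbb A^k$, a top exterior power of $I_x$ is spanned by a polynomial vector $G$ with coprime entries. After twisting $\rho$ by a power of $\det$, it satisfies (2), and the two fixed points give $w=0$ as before.

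   For general $x$, the matrix $\rho(df_{sx})=\rho(s^{1-d}df_{sx})$ then stays bounded as $s\to\infty$. So (2) gives $d\deg G\le\deg G$, and $G$ is constant. Thus $I_x$ is constant, and its zero set is a nonzero proper cone preserved by $df_x$ for all $x\in\mathbb A^k\setminus R$.

   By (G3), this cone is a union of subspaces spanned by eigenvectors of $df_p$. Let $U$ be one of its components. As $\mathbb A^k\setminus R$ is connected, every $df_x$ maps $U$ into $U$. So $p+U$ is invariant, contradicting (G1).

This proves the claim. Now take $f$ general, so that the claim holds and $f_\infty$ has no special subvariety of positive dimension. The latter is Theorem 2(i) for $k\ge3$ and is vacuous for $k=2$.

A proper periodic subvariety $Y\ne H_\infty$ of positive dimension would either be a curve meeting $\mathbb A^k$, or give preperiodic components of $Y\cap H_\infty$ of dimension between $1$ and $k-2$. Both are excluded. So $H_\infty$ is the only proper periodic subvariety of positive dimension.

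Let $Y\ne H_\infty$ be special of positive dimension, with data $Z,a,\psi$. After discarding isolated points, $Z$ is $H_\infty$ or $\mathbb P^k$. In the first case $Y$ is $f_\infty$-special, which is excluded.

In the second case, $f^a$ permutes the components of $\psi^{-1}(H_\infty)$, so $\psi^{-1}(H_\infty)=H_\infty$. If $Y$ is a curve meeting $\mathbb A^k$, the construction in Lemma 3(i) contradicts the claim. Otherwise the components of $Y\cap H_\infty$ are $f_\infty$-special of positive dimension, which is again excluded. ∎
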